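# Motion of skyrmion strings for the Landau–Lifshitz equation in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the undamped Landau–Lifshitz (Schrödinger map) equation for a magnetization whose energy is concentrated in a thin tube around a closed curve of arbitrary shape. By means of a relative energy, we prove that the curve moves by the binormal flow and that the thickness and phase of the tube solve a linear Schrödinger equation on the moving curve. The main new tool is a relative energy inequality of second order. It determines the thickness although the energy of a cross-section is scale invariant and does not prevent collapse.

**Contents.** 1 Introduction · 2 Model and main result · 3 Properties of the strong solution · 4 Integration-by-parts formulae · 5 Proof of the main result · 6 Existence of suitable weak solutions

## 1 Introduction

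The subject of this article is the dynamics of line solitons in an isotropic ferromagnet. The magnetization $m$ takes values in the unit sphere $\mathbb S^2$ and solves the Landau–Lifshitz equation
$$\partial_t m=m\times\Delta m. \tag{1.1}$$
In the plane, (1.1) has static solutions of degree one and energy $4\pi$, the skyrmions of Belavin and Polyakov [3]. Their position, size and phase are arbitrary. Placing a small skyrmion in every normal plane of a space curve gives a *skyrmion string*.

A thin string is expected to move like a vortex filament, that is, by the binormal flow. To our knowledge, a proof has been missing. Global classical solutions are not available for such data. Moreover, the energy does not fix the thickness, so a string might spread or collapse almost at once. We derive the motion law for smooth closed curves of arbitrary shape, together with the law for the thickness and the phase.

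We use a relative energy, as Emmrich and Lasarzik [8] did to prove weak-strong uniqueness for the Ericksen–Leslie system. Their energy is not convex in the director $d$, but it is convex in $\nabla d$ and the nonlinear quantity $|d|^2-1$. They build the relative energy from this quantity, obtain its evolution from the equation, and close a Gronwall estimate for weak solutions satisfying an energy inequality. In our problem the nonconvexity comes from the constraint $|m|=1$. The part of the nonlinear quantity is played by the topological vorticity of $m$, and the strong solution is a moving curve equipped with a normal field.

### 1.1 Review of known results

Global weak solutions of (1.1) were constructed by Sulem, Sulem and Bardos [24]; see Alouges and Soyeur [1] for the damped equation. Global regularity is known for small data (Bejenaru, Ionescu, Kenig and Tataru [2]). In the plane, a skyrmion of degree one can collapse in finite time (Merle, Raphaël and Rodnianski [19]).

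In the physics literature, the balance law for the topological vorticity is due to Papanicolaou and Tomaras [21]. Magnetic vortex rings were studied by Cooper [5] and by Niemi and Sutcliffe [20]. Kobayashi and Nitta [14] described the linear translation and size modes of a straight string. Rigorous motion laws are known for point vortices in planar ferromagnets (Lin and Shatah [16]; Kurzke, Melcher, Moser and Spirn [15]), and Lin and Wei [18] constructed travelling rings. In these three works an anisotropy fixes the size of the core. For the harmonic map heat flow, Lin and Wang [17] showed that concentration sets move by mean curvature in a weak sense. Their argument uses a monotonicity formula, which (1.1) lacks.

The closest work on the binormal flow as a singular limit concerns the Gross–Pitaevskii equation. Jerrard [10] treated circles, and Jerrard and Smets [13] nearly parallel filaments. Recently, del Pino, Juneman, Musso and Wei [6] constructed special solutions following any given smooth embedded flow. There, too, the equation prescribes the core, and the filament has no variable thickness.

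We borrow from Jerrard and Smets [11] the idea of pairing the vorticity with an extension $X$ of the unit tangent. They used it to prove weak-strong uniqueness for the binormal flow itself; see Fischer, Laux and Simon [9] for a diffuse-interface analogue. The field of [11] does not suffice here. It leaves errors of the order of the square root of the relative energy, a familiar obstacle in vortex dynamics (see Serfaty [22]). We remove them by making the strain of $\operatorname{curl}X$ conformal in the normal planes. This extends the use of test functions that are affine near a vortex, as in [12].

### 1.2 Notation

We work on a flat torus $\Omega=\mathbb R^3/(R\mathbb Z)^3$ of arbitrary size. Integrals without a domain are taken over $\Omega$, and $\|\cdot\|$ is the norm of $L^2(\Omega)$. Repeated indices are summed, $\mathbf e_k$ is the standard basis, and $\partial_vf=(v\cdot\nabla)f$.

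Let $\gamma:\mathbb R/L\mathbb Z\times[0,T]\to\Omega$ be a smooth family of embedded curves $\Gamma_t$, parametrized by arclength $s$. We write $\tau=\partial_s\gamma$ and $\kappa=\partial_s\tau$, and $\mathcal H^1_t$ is the length measure on $\Gamma_t$. Each normal plane is a complex line with $iv=\tau\times v$, so the quotient of two normal vectors is a complex number. The operators $D_s$ and $D_t$ differentiate a normal field and project the result onto the normal plane.

Let $r=\operatorname{dist}(x,\Gamma_t)$, and let $r_0>0$ be small. A point with $r<2r_0$ is written as $x=\gamma(s,t)+y$ with $y\perp\tau$. Functions of $(s,t)$ are extended constantly along the normal discs. We fix a smooth cut-off $\chi=\chi(r)\in[0,1]$ with $\chi=1$ for $r\le r_0$ and $\chi=0$ for $r\ge 3r_0/2$. At a fixed time we use local normal frames $n_1$, $n_2=in_1$ with $D_sn_k=0$. The coordinates $(y_1,y_2,s)$ are then orthogonal, with scale factors $(1,1,h)$, where $h=1-\kappa\cdot y$.

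A smooth function of order $O(r^k)$ loses at most one order under differentiation. It loses none under differentiation along a smooth field tangent to $\Sigma=\{(x,t):x\in\Gamma_t\}$.

Constants $c$ may depend on $\Omega$, $T$, the strong solution and an upper bound for the initial energy. They never depend on the parameters $\varepsilon$ and $\delta$ below.

## 2 Model and main result

We treat (1.1) together with its regularization by a higher-order exchange term,
$$\partial_tm=m\times(\Delta m-\delta\Delta^2m),\qquad m(0)=m_0,\qquad 0\le\delta\le1. \tag{2.1}$$
The energy density, the stress and the topological vorticity are defined by
$$e=\tfrac12|\nabla m|^2,\qquad S_{kl}=\partial_km\cdot\partial_lm,\qquad \omega\cdot(v\times v')=m\cdot(\partial_vm\times\partial_{v'}m).$$
Note that $|\omega|\le e$. The spin density and the spin current are
$$\rho=1-m_3,\qquad j=m_1\nabla m_2-m_2\nabla m_1 .$$
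We set $E_\delta(m)=\int e+\frac\delta2\|\Delta m\|^2$ and $E_0=E_\delta(m_0)$. Smooth solutions of (1.1) conserve the energy and satisfy (see [21])
$$\operatorname{div}\omega=0,\qquad \partial_t\omega=-\operatorname{curl}\operatorname{div}S. \tag{2.2}$$

**Definition 2.1.** A map $m\in C([0,T];L^2)$ with $|m|=1$ and $m(0)=m_0$ is a *weak solution* of (2.1) if $E_\delta(m(t))\le E_0<\infty$ for all $t$ and, in the sense of distributions,
$$\partial_tm=\partial_k(m\times\partial_km)-\delta\Delta(m\times\Delta m)+2\delta\,\partial_k(\partial_km\times\Delta m). \tag{2.3}$$

For a weak solution, $N=\int\rho$ is constant in time, and
$$\zeta(t):=E_0-\int e(t)\ \ge\ \tfrac\delta2\|\Delta m(t)\|^2 .$$

**Definition 2.2.** A weak solution is *suitable* if $\operatorname{div}\omega(t)=0$ for all $t$ and
$$\Big|\Big[\int X\cdot\omega\Big]_0^t-\int_0^t\!\!\int\big(\partial_tX\cdot\omega+\nabla Y:S\big)\Big|\le c_\Omega\int_0^t\|Y\|_{C^2}\,\zeta \tag{2.4}$$
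for all $t$ and all smooth vector fields $X$, where $Y=\operatorname{curl}X$. The constant $c_\Omega$ depends only on $\Omega$ and is fixed in Section 6.

Thus the balance law may fail by no more than the energy defect, as for energy-variational solutions [7]. By (2.2), classical solutions of (1.1) are suitable.

**Definition 2.3.** Let $\gamma$ be as in Section 1.2, and let $z$ be a smooth normal field without zeros. The pair $(\gamma,z)$ is a *framed binormal flow* if
$$\partial_t\gamma=\tau\times\kappa . \tag{2.5}$$
It is a *strong solution* if, in addition, $\int_0^L|z|^2\,ds=1$ and
$$D_tz=i\Big(D_s^2z+\tfrac12|\kappa|^2z\Big). \tag{2.6}$$
We write $a=D_sz/z$ and $u=2\operatorname{Im}a$.

Every smooth embedded binormal flow can be framed by solving $D_tz=0$. Every smooth embedded curve with a smooth normalized normal field without zeros generates a strong solution, at least for a short time. For a circle, a constant multiple of $e^{i|\kappa|^2t/2}\kappa$ gives one for all times.

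The string of thickness $\varepsilon|z|$ around $\Gamma_0$ is the smooth map $m_{0,\varepsilon}$ that equals $\mathbf e_3$ for $r\ge2r_0$ and is given in the tube by
$$\frac{m_1+im_2}{1+m_3}=\varepsilon\,\chi\,\frac{z(s,0)}{y}. \tag{2.7}$$
Our main result reads as follows.

**Theorem 2.4.** *Let $(\gamma,z)$ be a strong solution on $[0,T]$. For every $\varepsilon\in(0,\frac12)$ there is a weak solution $m_\varepsilon$ of (1.1) with initial value $m_{0,\varepsilon}$ such that the following holds. We have $N=4\pi\varepsilon^2|\log\varepsilon|+O(\varepsilon^2)$ and $\int r^2e\le cN$, and for every $t\in[0,T]$,*
$$e\to4\pi\,\mathcal H^1_t,\qquad \omega\to4\pi\,\tau\,\mathcal H^1_t, \tag{2.8}$$
$$\frac\rho N\to|z|^2\,\mathcal H^1_t,\qquad \frac{\chi\,\tau\cdot j}N\to u|z|^2\,\mathcal H^1_t \tag{2.9}$$
*in the sense of distributions as $\varepsilon\to0$.*

*The same is true for every family of suitable weak solutions of (2.1) with these initial values and $0\le\delta\le\varepsilon^4$. In particular, it is true for the classical solutions of (1.1) whenever they exist on $[0,T]$.*

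The limits (2.9) determine $z$ up to a phase depending only on time. Theorem 2.4 rests on a stability result that does not require the special form (2.7). It involves a constant $\Lambda$ and a vector field $X$, constructed in Lemma 3.1, with $|X|\le1$ and $X=\tau$ on $\Gamma_t$. Put
$$\mathcal E_0=E_0-\int X(0)\cdot\omega(m_0)\ \ge0 .$$

**Theorem 2.5.** *(i) Let $(\gamma,z)$ be a framed binormal flow and $m$ a suitable weak solution. Then, for all $t\in[0,T]$ and all vector fields $\varphi\in C^2$,*
$$\int r^2e\le c\,\mathcal E_0,\qquad \Big|\int\varphi\cdot\omega-\frac{E_0}L\int\varphi\cdot\tau\,d\mathcal H^1_t\Big|\le c\,\|\varphi\|_{C^2}\sqrt{\mathcal E_0}.$$

*(ii) Let $(\gamma,z)$ be a strong solution. Consider a sequence of suitable weak solutions with bounded initial energies, $0<N\to0$ and $\delta=o(N)$, such that*
$$\rho(0)/N\to|z(\cdot,0)|^2\,\mathcal H^1_0,\qquad \mathcal E_0\le\Lambda N+o(N).$$
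*Then (2.9) holds for every $t\in[0,T]$.*

Part (i) covers all well-prepared data. Indeed, $\mathcal E_0\to0$ whenever $\omega(m_0)\to\mu\tau\mathcal H^1_0$ and $E_0\to\mu L$ for some $\mu>0$. The last hypothesis in (ii) says that $\mathcal E_0$ is as small as possible at order $N$; see (5.4).

**Lemma 2.6.** *For $\delta>0$ and $m_0\in H^2(\Omega;\mathbb S^2)$, a suitable weak solution exists on $[0,T]$.*

**Remark 2.7.** We do not claim that the solutions in Theorem 2.4 stay smooth, nor that every weak solution of (1.1) behaves in this way. The results stop when the curve touches itself. Theorem 2.4 and Theorem 2.5(ii) also stop when $z$ develops a zero.

## 3 Properties of the strong solution

Let $(\gamma,z)$ be a framed binormal flow and $\Lambda=1+\max|\kappa|^2$. In the tube, we set
$$w=\frac yz,\qquad \nu=\frac{\tau+ay}{|\tau+ay|},\qquad q=q_2+q_3,\qquad q_2=\frac\Lambda2|y|^2+\frac14|\kappa|^2|y|^2-\frac12(\kappa\cdot y)^2,$$
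where $q_3$ is a cubic form in $y$ that remains to be chosen. On $\Omega$, we set
$$X=\chi\,(1-q)\,\nu,\qquad Y=\operatorname{curl}X,\qquad p=\tfrac12(1-|X|^2). \tag{3.1}$$

A dot denotes the material derivative $\partial_t+\partial_Y$. Let $A=(\nabla Y)_{\rm sym}$, let $\Pi$ be the orthogonal projection onto $\nu^\perp$, and let $A^\circ$ be the trace-free part of the restriction of $A$ to $\nu^\perp$. The letter $Q$ stands for any harmonic quadratic form $\operatorname{Re}(c_1(s,t)w^2)$ with smooth $c_1$. In this notation, $q_2=\frac\Lambda2r^2+Q$.

**Lemma 3.1.** *The form $q_3$ and the radius $r_0$ can be chosen such that:*

- *(a) $c^{-1}r^2\le p\le\min\{cr^2,\frac12\}$ and $p=\frac\Lambda2r^2+Q+O(r^3)$;*
- *(b) $Y=\partial_t\gamma+u\tau$ on $\Sigma$;*
- *(c) $A^\circ=O(r^2)$;*
- *(d) $\theta:=-\dot q-q\,\nu\cdot\partial_\nu Y=Q+O(r^3)$;*
- *(e) $M:=\Pi\,\partial_\nu Y-\dot\nu=O(r)$, and $M=O(r^2)$ if (2.6) holds.*

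*Proof.* Since $q_2\ge\frac\Lambda4r^2$, assertion (a) holds for any smooth $q_3$ once $r_0$ is small.

*Step 1: the velocity field.* Write $X=X_\perp+X_\tau\tau$. In the tube coordinates, the curl is given by
$$Y_\perp=\frac ih\big(\partial_sX_\perp-\nabla_y(hX_\tau)\big),\qquad Y_\tau=\partial_{y_1}(X\cdot n_2)-\partial_{y_2}(X\cdot n_1).$$
We have $X_\perp=ay+O(r^3)$ and $X_\tau=1-q_2-\frac12|a|^2r^2+O(r^3)$. Moreover,
$$\nabla_yq_2=(\Lambda+\tfrac12|\kappa|^2)y-(\kappa\cdot y)\kappa,\qquad \kappa/h=\kappa+(\kappa\cdot y)\kappa+O(r^2).$$
The two terms $(\kappa\cdot y)\kappa$ cancel, and we obtain
$$Y=i\kappa+u\tau+by+O(r^2),\qquad b=i\big(\partial_sa+|a|^2+\tfrac12|\kappa|^2+\Lambda\big). \tag{3.2}$$
This proves (b). In particular, $\partial_t+\partial_Y$ is tangent to $\Sigma$.

*Step 2: the strain.* Since $y\mapsto by$ is complex linear, $A^\circ$ vanishes on $\Sigma$. Its linear part in $y$ is therefore a linear map from the normal plane into the trace-free symmetric forms on that plane. These maps form a space of dimension four.

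The term $q_3$ leaves $\nu$ unchanged and contributes $i\nabla_yq_3+O(r^3)$ to $Y$. Hence it contributes $(i\nabla_y^2q_3)_{\rm sym}$ to the linear part of $A^\circ$. If this contribution vanishes, then $\partial_{y_1}\partial_{y_2}q_3=0$ and $\partial_{y_1}^2q_3=\partial_{y_2}^2q_3$, which forces $q_3=0$. The cubic forms also have dimension four. So exactly one $q_3$, depending smoothly on $(s,t)$, yields (c).

*Step 3: trajectories.* Along a trajectory $x=\gamma(s,t)+y$ of $Y$, formulae (2.5) and (3.2) give $\dot s=u+O(r)$ and $\dot y_\perp=by+O(r^2)$. On the other hand, $y=wz$ implies
$$\dot y_\perp=\dot wz+w(D_tz+\dot sD_sz).$$
Using $i|a|^2-ua=ia^2$ and $\partial_sa+a^2=D_s^2z/z$, we find
$$(r^2)^{\displaystyle\cdot}=2(\operatorname{Re}b)\,r^2+O(r^3),\qquad \dot w=(i\Lambda-f)\,w+O(r^2), \tag{3.3}$$
where $f=(D_tz-iD_s^2z-\frac i2|\kappa|^2z)/z$ is the residual of (2.6).

By (3.3), the material derivative of a form $Q$ is again of the type $Q+O(r^3)$. Since $\operatorname{div}Y=0$, we have $\nu\cdot\partial_\nu Y=-2\operatorname{Re}b$ on $\Sigma$. The contributions of $\frac\Lambda2r^2$ to the two terms of $\theta$ thus cancel at second order, and (d) follows.

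*Step 4: the line field.* For a vector $v=v_\perp+v_\tau\tau$, we have
$$z\,\partial_vw=v_\perp-h^{-1}v_\tau\,ay. \tag{3.4}$$
Hence $\partial_\nu w=O(r^2)$, and $|\partial_vw|\ge c^{-1}|v|$ for $v\perp\nu$ if $r_0$ is small. Commuting the two derivatives gives
$$(\partial_\nu w)^{\displaystyle\cdot}-\partial_\nu\dot w=-\partial_Mw-(\nu\cdot\partial_\nu Y)\,\partial_\nu w .$$
Both derivatives are tangent to $\Sigma$. By (3.3), the left-hand side is therefore $(\partial_\nu f)w+O(r^2)$. Since $M\perp\nu$, assertion (e) follows. ∎

## 4 Integration-by-parts formulae

From now on, $X$ is the field (3.1). For $m\in H^1(\Omega;\mathbb S^2)$, we define
$$G(v)=m\times\partial_vm-\partial_{X\times v}m,\qquad G_k=G(\mathbf e_k),\qquad \sigma=\tfrac14\big(|G|^2+|\partial_Xm|^2\big).$$
Since $G(X)=m\times\partial_Xm$, we have $\frac14|G|^2\le\sigma\le\frac12|G|^2$. By $G^3$ we denote the vector with components $G_k\cdot\mathbf e_3$.

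**Lemma 4.1.** *Every $m\in H^1(\Omega;\mathbb S^2)$ satisfies*
$$e-X\cdot\omega=\sigma+pe, \tag{4.1}$$
$$j=X\times\nabla\rho+G^3,\qquad |G^3|\le\sqrt{2\rho}\,|G|. \tag{4.2}$$
*Every weak solution satisfies*
$$\partial_tm+\partial_Ym=\partial_kG_k+g_\delta,\qquad \|g_\delta(t)\|_{(C^2)^*}\le c\sqrt{\delta\zeta(t)}. \tag{4.3}$$

*Proof.* In an oriented orthonormal frame whose third vector points along $X$,
$$|G|^2=\big|m\times\partial_1m-|X|\partial_2m\big|^2+\big|m\times\partial_2m+|X|\partial_1m\big|^2+|\partial_3m|^2 .$$
Expanding the squares gives $|G|^2+|\partial_Xm|^2=2(1+|X|^2)e-4X\cdot\omega$, which is (4.1).

Next, $\partial_{X\times\mathbf e_k}f=(\nabla f\times X)_k$ for every function $f$. The third component of $m\times\partial_km$ is $j_k$, and $G_k$ is tangent to the sphere at $m$. This gives (4.2), because $m_1^2+m_2^2\le2\rho$.

Finally, $\operatorname{div}(\nabla f\times X)=-\partial_Yf$. Hence (4.3) follows from (2.3) and $\delta\|\Delta m\|\le\sqrt{2\delta\zeta}$. ∎

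**Lemma 4.2.** *Let $m\in H^1(\Omega;\mathbb S^2)$ with $\operatorname{div}\omega=0$. Then*
$$\Big|\int\big(\partial_tX\cdot\omega+\nabla Y:S-\chi\theta\,e\big)\Big|\le c\int\big(|G|^2+r^ke\big)$$
*holds with $k=2$ for a framed binormal flow and with $k=4$ for a strong solution.*

*Proof.* As $\operatorname{div}\omega=0$, we may replace $\partial_tX$ by
$$P=\partial_tX+\nabla(X\cdot Y)=\dot X+\nabla Y^TX .$$
The second equality holds because $Y\times\operatorname{curl}X=0$. For $r\ge r_0$, the integrand is bounded by $ce\le cr^4e$.

For $r<r_0$, we use an oriented orthonormal frame with third vector $\nu$ and put $\xi=\partial_2m-m\times\partial_1m$. The definition of $G$ gives
$$|\xi|+|\partial_3m|\le c\beta,\qquad \beta:=|G|+r^2|\nabla m|.$$
Substituting $\partial_2m=m\times\partial_1m+\xi$, we obtain for $l=1,2$
$$\omega_3=e+O(\beta^2),\qquad \omega_l=-S_{l3}+O(\beta^2),\qquad S_{33}=O(\beta^2),$$
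$$|S_{11}-S_{22}|+|S_{12}|+|S_{l3}|\le c\beta|\nabla m| .$$
Since $\operatorname{tr}A=0$, it follows that
$$\big|P\cdot\omega+A:S-(P\cdot\nu-\nu\cdot A\nu)\,e\big|\le c\big(|\Pi(2A\nu-P)|+|A^\circ|\big)\beta|\nabla m|+c\beta^2 .$$
From $X=(1-q)\nu$, we compute
$$P\cdot\nu-\nu\cdot A\nu=\theta,\qquad \Pi(2A\nu-P)=M+O(r^2).$$
Lemma 3.1(c), (e) and Young's inequality complete the proof. ∎

The next formula relates the second moments of the vorticity to the conserved quantity $N$. We set
$$\mathcal V=\int r^2\rho .$$

**Lemma 4.3.** *Let $\eta$ be smooth on $\Omega\times[0,T]$ with $\eta=\frac\lambda2r^2+Q+O(r^3)$ for a constant $\lambda$. Then every $m\in H^1(\Omega;\mathbb S^2)$ satisfies*
$$\Big|\int\eta\,m_3\,X\cdot\omega-\lambda N\Big|\le c_\eta\sqrt{\mathcal V}\,\big(\sqrt N+\|G\|\big).$$

*Proof.* We have $m_3\,\omega=\nabla m_1\times\nabla m_2=\frac12\operatorname{curl}j$. With $Z=\operatorname{curl}(\eta X)=\nabla\eta\times X+\eta Y$, formula (4.2) and two integrations by parts give
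$$\int\eta\,m_3\,X\cdot\omega=\frac12\int Z\cdot j=-\frac12\int\rho\operatorname{div}(Z\times X)+\frac12\int Z\cdot G^3 .$$
Here $Z=O(r)$. Since $\partial_X\eta=O(r^2)$, we also have $Z\times X=-\nabla\eta+O(r^2)$, and thus $\operatorname{div}(Z\times X)=-2\lambda+O(r)$. The error is therefore at most $c_\eta\int(r\rho+r\sqrt\rho\,|G|)$, and the Cauchy–Schwarz inequality applies. ∎

## 5 Proof of the main result

The relative energy of a weak solution is
$$\mathcal E(t)=E_0-\int X\cdot\omega=\zeta+\int(\sigma+pe), \tag{5.1}$$
where we used (4.1). At second order, we work with $\mathcal E-\Lambda N$ and with
$$\mathcal W(t)=\zeta+\int\big(|G|^2+r^4e+r^2\rho\,e\big).$$

**Lemma 5.1.** *Let $(\gamma,z)$ be a framed binormal flow and $m$ a suitable weak solution. Then*
$$\zeta+\|G\|^2+\int r^2e\le c\,\mathcal E(t)\le c\,\mathcal E_0\,e^{ct}\qquad\text{for all }t\in[0,T]. \tag{5.2}$$

*Proof.* The first inequality follows from (5.1) and Lemma 3.1(a). By (2.4) and Lemma 4.2,
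$$\mathcal E(t)\le\mathcal E_0+\int_0^t\Big(\Big|\int\chi\theta\,e\Big|+c\zeta+c\int\big(|G|^2+r^ke\big)\Big). \tag{5.3}$$
Take $k=2$. Since $|\chi\theta|\le cr^2$, the integrand is at most $c\mathcal E$, and Gronwall's lemma applies. ∎

**Lemma 5.2.** *Every weak solution satisfies*
$$c^{-1}\mathcal W-c\sqrt{N\mathcal V}\le\mathcal E-\Lambda N\le c\,\mathcal W+c\sqrt{N\mathcal V}. \tag{5.4}$$
*If $m$ is suitable and $(\gamma,z)$ is a strong solution, then*
$$\sup_{[0,T]}\mathcal W\le c\,(\mathcal E_0-\Lambda N)_++c\sup_{[0,T]}\sqrt{N\mathcal V}. \tag{5.5}$$

*Proof.* By (4.1), $X\cdot\omega=(1-p)e-\sigma$. Therefore
$$\sigma+pe-p\,m_3\,X\cdot\omega=(1+pm_3)\,\sigma+p^2e+p(1-p)\rho\,e .$$
Since $0\le p\le\frac12$ and $p$ is comparable to $r^2$, the right-hand side is comparable to $|G|^2+r^4e+r^2\rho e$. We integrate and apply Lemma 4.3 with $\eta=p$ and $\lambda=\Lambda$. The term $\sqrt{\mathcal V}\|G\|$ is absorbed by Young's inequality, since $\mathcal V\le c\sqrt{N\mathcal V}$. This proves (5.4).

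Next, we write
$$e=m_3\,X\cdot\omega+\rho e+m_3(\sigma+pe).$$
By Lemma 3.1(d), Lemma 4.3 applies to $\eta=\chi\theta$ with $\lambda=0$. Consequently,
$$\Big|\int\chi\theta\,e\Big|\le c\,\mathcal W+c\sqrt{N\mathcal V}.$$
We insert this into (5.3) with $k=4$ and subtract $\Lambda N$ from both sides. Together with (5.4), this gives
$$\mathcal W(t)\le c\,(\mathcal E_0-\Lambda N)_++c\sup_{[0,T]}\sqrt{N\mathcal V}+c\int_0^t\mathcal W .$$
Gronwall's lemma yields (5.5). ∎

To use (5.5), we must show that the string does not lose its spin by radiation.

**Lemma 5.3.** *Under the assumptions of Theorem 2.5(ii), $\sup_{[0,T]}\mathcal V=o(N)$.*

*Proof.* It suffices to argue along a subsequence. Let
$$\psi=m_1+im_2,\qquad \Psi=\psi/\sqrt N,\qquad H_k=(G_k\cdot\mathbf e_1+i\,G_k\cdot\mathbf e_2)/\sqrt N .$$
By $|\psi|^2\le2\rho$ and Lemma 5.1, the functions $\Psi$, $r\nabla\Psi$ and $H$ are bounded in $L^2$, uniformly in time. By (4.3),
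$$\partial_t\Psi+\partial_Y\Psi=\operatorname{div}H+O(\sqrt\delta)\qquad\text{in }L^\infty(0,T;(C^2)^*).$$
We may thus assume that $\Psi\to\Psi_*$ in $C([0,T];H^{-1})$ and $H\rightharpoonup H_*$ weakly in $L^2(0,T;L^2)$. The limit satisfies $\partial_t\Psi_*+\partial_Y\Psi_*=\operatorname{div}H_*$. Moreover, $\Psi_*(0)=0$, because $\mathcal V(0)=o(N)$ by assumption.

The definition of $G$ gives
$$H_k=i\,\partial_k\Psi-\partial_{X\times\mathbf e_k}\Psi-\frac i{\sqrt N}\big(\rho\,\partial_k\psi+\psi\,\partial_km_3\big).$$
After multiplication by $r$, the last term has $L^1$-norm at most $c\|r\nabla m\|\le c\sqrt N$. Hence the distribution
$$H_{*,k}-i\,\partial_k\Psi_*+\partial_{X\times\mathbf e_k}\Psi_*\in L^2(0,T;H^{-1})$$
is supported on $\Sigma$.

This distribution vanishes, since a curve has zero capacity. Indeed, let $\chi_\alpha$ equal $0$ for $r\le\alpha^2$, equal $1$ for $r\ge\alpha$, and be affine in $\log r$ in between. Then $\chi_\alpha\varphi\to\varphi$ in $L^2(0,T;H^1)$ as $\alpha\to0$, for every smooth $\varphi$.

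It follows that $\operatorname{div}H_*=i\Delta\Psi_*+\partial_Y\Psi_*$. Thus $\partial_t\Psi_*=i\Delta\Psi_*$ on all of $\Omega\times(0,T)$, and so $\Psi_*=0$. Since $r\Psi(t)$ is bounded in $H^1$, Rellich's theorem gives $\sup_t\|r\psi\|^2=o(N)$.

Finally, $\|r\rho\|_{L^1}\le cN$ and $\|r\rho\|_{L^6}\le c\|r\rho\|_{H^1}\le c\sqrt N$. Interpolation yields $\|r\rho\|^2\le cN^{7/5}$. The assertion follows from $2\rho=|\psi|^2+\rho^2$. ∎

*Proof of Theorem 2.5.* (i) The first estimate is contained in (5.2). For the second, fix $t$ and let $\bar\varphi$ be the mean of $\varphi\cdot\tau$ over $\Gamma_t$. Choose a periodic function $\phi_0$ of mean zero with $\phi_0'=\varphi(\gamma)\cdot\tau-\bar\varphi$, and set
$$\phi=\chi\,\big(\phi_0(s)+y\cdot\varphi(\gamma(s,t))\big).$$
The field $\varphi-\bar\varphi X-\nabla\phi$ vanishes on $\Gamma_t$ and is therefore bounded by $c\|\varphi\|_{C^2}\,r$. Since $\operatorname{div}\omega=0$,
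$$\Big|\int\varphi\cdot\omega-\bar\varphi\,(E_0-\mathcal E)\Big|\le c\|\varphi\|_{C^2}\int r\,e\le c\|\varphi\|_{C^2}\sqrt{E_0\,\mathcal E}.$$
Together with $\mathcal E\le2E_0$ and (5.2), this proves (i).

(ii) Lemmas 5.2 and 5.3 give
$$\sup_{[0,T]}\mathcal W=o(N). \tag{5.6}$$
Fix $t$, and let $\varphi$ solve $\dot\varphi=0$ with arbitrary smooth values at time $t$. By (4.2) and the third component of (4.3),
$$\Big|\Big[\int\varphi\rho\Big]_0^t\Big|\le c_\varphi\int_0^t\big(\sqrt N\,\|G\|+\sqrt{\delta\zeta}\big)=o(N).$$
Equation (2.6) implies $\partial_t|z|^2+\partial_s(u|z|^2)=0$. By Lemma 3.1(b), the integral $\int\varphi|z|^2\,d\mathcal H^1_t$ is therefore constant in time. This proves the first limit in (2.9).

For any smooth $\varphi$, formula (4.2) gives
$$\int\varphi\chi\,\tau\cdot j=-\int\rho\operatorname{div}(\varphi\chi\,\tau\times X)+O\big(\sqrt N\,\|G\|\big). \tag{5.7}$$
Since $\tau\times X=iay+O(r^3)$, the divergence equals $-u\varphi$ on $\Gamma_t$. The second limit follows from the first and (5.6). ∎

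**Lemma 5.4.** *Let $(\gamma,z)$ be a strong solution and $0\le\delta\le\varepsilon^4$. The initial values (2.7) satisfy*
$$N=4\pi\varepsilon^2|\log\varepsilon|+O(\varepsilon^2),\qquad E_0=4\pi L+O(N),\qquad \mathcal E_0=\Lambda N+o(N),$$
*and $\rho(0)/N\to|z(\cdot,0)|^2\mathcal H^1_0$.*

*Proof.* For $r\ge r_0$, the derivatives of $m_{0,\varepsilon}$ are $O(\varepsilon)$ and $\rho=O(\varepsilon^2)$.

For $r<r_0$, we have $m_{0,\varepsilon}=U(w/\varepsilon)$, where $U:\mathbb C\to\mathbb S^2$ is the planar skyrmion. It satisfies $U\times dU(\xi)=dU(i\xi)$ for all $\xi\in\mathbb C$. Explicitly,
$$\rho=\frac{2\varepsilon^2|z|^2}{\varepsilon^2|z|^2+r^2},\qquad \frac12|\nabla_ym|^2=\frac{4\varepsilon^2|z|^2}{(\varepsilon^2|z|^2+r^2)^2},\qquad |\partial_\tau m|\le cr|\nabla_ym| .$$
Moreover, $\|\Delta m_{0,\varepsilon}\|^2\le c\varepsilon^{-2}$. Integration over the normal discs gives the assertions on $N$, $E_0$ and $\rho(0)$; the term $\kappa\cdot y$ in the volume element drops out by symmetry. It also gives
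$$\zeta(0)+\mathcal V(0)+\int(r^4e+r^2\rho e)\le c\varepsilon^2 .$$

It remains to estimate $G$. We have
$$X\times v=iv_\perp-iv_\tau\,ay+O(r)\tau+O(r^2).$$
By (3.4), this implies $i\partial_vw-\partial_{X\times v}w=O(r^2)$ for unit vectors $v$. Hence $|G|\le cr^2|\nabla m|$ for $r<r_0$, and so $\mathcal W(0)\le c\varepsilon^2$. Now (5.4) yields $\mathcal E_0=\Lambda N+o(N)$. ∎

*Proof of Theorem 2.4.* *Step 1: suitable weak solutions.* By Lemma 5.4, Theorem 2.5(ii) applies to every family of suitable weak solutions with the initial values (2.7) and $\delta\le\varepsilon^4$. Thus (2.9) holds. By (5.2) and (5.6), we also have for all $t$
$$\int e\le4\pi L+cN,\qquad \int r^2e\le cN,\qquad \|G\|^2=o(N). \tag{5.8}$$
Since the family is arbitrary, the last estimate is uniform over all such solutions.

*Step 2: the limit $\delta\to0$.* Fix $\varepsilon$ and take the solutions $m^\delta$ of Lemma 2.6. They are bounded in $L^\infty(0,T;H^1)$, and their time derivatives are bounded in $L^\infty(0,T;(C^2)^*)$. A subsequence therefore converges in $C([0,T];L^2)$ to a weak solution $m_\varepsilon$ of (1.1). For each $t$, both $\nabla m^\delta$ and $G(m^\delta)$ converge weakly in $L^2$. Hence $m_\varepsilon$ satisfies (5.8).

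Choose $\delta(\varepsilon)\le\varepsilon^4$ such that $\sup_t\|m^{\delta(\varepsilon)}-m_\varepsilon\|\le\varepsilon^2=o(N)$. Step 1 then gives the first limit in (2.9) for $m_\varepsilon$. The second follows from (5.7) and (5.8).

*Step 3: the string does not collapse.* We deduce (2.8) from (5.8) and (2.9) alone, so the argument covers both kinds of solutions. Fix $t$. The definition of $G$ implies
$$|\partial_sm|+|\partial_{y_2}m-m\times\partial_{y_1}m|\le c\big(|G|+r|\nabla m|\big). \tag{5.9}$$
For $0<\alpha\le r_0$, let
$$\mu_\alpha(s)=N^{-1}\int_{|y|<\alpha}\rho\,dy .$$
By $|\partial_s\rho|\le\sqrt{2\rho}\,|\partial_sm|$, (5.8) and (5.9), the functions $\sqrt{\mu_\alpha}$ are bounded in $H^1(\mathbb R/L\mathbb Z)$. So (2.9) implies that $\mu_\alpha\to|z|^2$ uniformly in $s$, for each fixed $\alpha$.

Let $K\ge1$. We call $s$ *good* if the restriction of $m$ to the disc $B=\{|y|<r_0\}$ at $s$ is in $H^1$ and $\int_B(|G|^2+r^2e)\,dy\le KN$. The other values of $s$ have measure at most $c/K$. For good $s$, (5.9) gives
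$$I(s):=\frac12\int_B|\nabla_ym|^2\,dy=\int_B\omega\cdot\tau\,dy+O(KN).$$

The annulus $r_0/2<|y|<r_0$ carries energy $O(KN)$. It therefore contains a circle on which the squared $H^1$-seminorm of $m$ is $O(KN)$. Outside this circle, we replace $m$ by the normalized linear interpolation to a constant, at an energy cost $O(KN)$. The Jacobian integral of an $H^1$ map from a disc to $\mathbb S^2$ with constant boundary values lies in $4\pi\mathbb Z$ (see [4]). Hence
$$I(s)=4\pi k+O(KN)\qquad\text{for an integer }k\ge0 .$$

Suppose that $k=0$. Since $|m-\mathbf e_3|^2=2\rho$, the Hölder and Sobolev inequalities on $B$ give
$$N\mu_\alpha(s)\le c\alpha\,\|m-\mathbf e_3\|^2_{L^4(B)}\le c\alpha\big(I(s)+N\mu_{r_0}(s)\big)\le c\alpha KN .$$
Fix $\alpha$ with $c\alpha K<\frac12\min|z|^2$. For small $\varepsilon$, the last estimate contradicts $\mu_\alpha\to|z|^2$. Thus $I(s)\ge4\pi-cKN$ for all good $s$.

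Letting $\varepsilon\to0$ and then $K\to\infty$, we obtain
$$\liminf\int\varphi\,e\ge4\pi\int\varphi\,d\mathcal H^1_t$$
for every smooth $\varphi\ge0$. The first bound in (5.8) now forces $e\to4\pi\mathcal H^1_t$. Finally, $|\omega|\le e$ and (4.1) imply
$$|\omega-eX|^2\le2e\,(e-X\cdot\omega)=2e(\sigma+pe).$$
By (5.8), $\omega-eX\to0$ in $L^1$, which completes the proof of (2.8). ∎

## 6 Existence of suitable weak solutions

*Proof of Lemma 2.6.* We adapt the penalization of Alouges and Soyeur [1]. We use the Aubin–Lions–Simon lemma [23] in the following form: a set that is bounded in $L^\infty(0,T;H^2)\cap H^1(0,T;H^{-2})$ is relatively compact in $C([0,T];W^{1,4})$. In three dimensions, convergence in this space is in particular uniform.

*Step 1: the penalized equation.* For $\alpha,\beta\in(0,1]$, consider
$$\alpha\,\partial_tm-m\times\partial_tm-\Delta m+\delta\Delta^2m+\beta^{-1}(|m|^2-1)m=0,\qquad m(0)=m_0 . \tag{6.1}$$
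The Fourier–Galerkin system can be solved for $\partial_tm$, since $v\mapsto\alpha v-m\times v$ is coercive. Testing with $\partial_tm$ and passing to the limit, we obtain a solution of (6.1) with
$$E_\delta(m(t))+\frac1{4\beta}\big\||m(t)|^2-1\big\|^2+\alpha\int_0^t\|\partial_tm\|^2\le E_0 . \tag{6.2}$$
The equation shows that $m\in L^2(0,T;H^4)$, so we may multiply it by $\partial_Ym$ for any smooth $Y=\operatorname{curl}X$. The penalty term drops out because $\operatorname{div}Y=0$, and we get
$$\int(m\times\partial_tm-\alpha\,\partial_tm)\cdot\partial_Ym-\int\nabla Y:S=\delta\int\Delta m\cdot\big(\Delta Y_k\,\partial_km+2\,\partial_lY_k\,\partial_k\partial_lm\big).$$
On the torus, $\|\nabla m\|+\|\nabla^2m\|\le c\|\Delta m\|$. By (6.2), the right-hand side is thus bounded in absolute value by $c_\Omega\|Y\|_{C^2}\zeta$. This fixes $c_\Omega$.

*Step 2: $\beta\to0$.* By (6.2), a subsequence converges in $C([0,T];W^{1,4})$, and the time derivatives converge weakly in $L^2(0,T;L^2)$. The limit has unit length and satisfies the estimate of Step 1, integrated in time. Taking the cross product of (6.1) with $m$ before passing to the limit, we obtain (2.3) with the additional term $\alpha\,m\times\partial_tm$ on the left-hand side.

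The limit is continuous, so it can be approximated by mollifying in space and projecting onto $\mathbb S^2$. For the approximations, the pull-back of the area form is closed in space-time. In the limit, this gives $\operatorname{div}\omega=0$ and
$$\Big[\int X\cdot\omega\Big]_0^t=\int_0^t\!\!\int\big(\partial_tX\cdot\omega+(m\times\partial_tm)\cdot\partial_Ym\big).$$
Hence (2.4) holds up to the term $\alpha\int_0^t\!\int\partial_tm\cdot\partial_Ym$, which is $O(\sqrt\alpha)$ by (6.2).

*Step 3: $\alpha\to0$.* We have $\alpha\,\partial_tm\to0$ in $L^2(0,T;L^2)$, and the equation bounds $\partial_tm$ in $L^2(0,T;H^{-2})$. A subsequence therefore converges in $C([0,T];W^{1,4})$, and weakly in $H^2$ at every time. Then $\omega$ and $S$ converge in $C([0,T];L^1)$, and $\zeta$ converges uniformly. The limit is a suitable weak solution. ∎

## References

[1] F. Alouges and A. Soyeur. On global weak solutions for Landau–Lifshitz equations: existence and nonuniqueness. *Nonlinear Anal.* 18 (1992).

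[2] I. Bejenaru, A. D. Ionescu, C. E. Kenig and D. Tataru. Global Schrödinger maps in dimensions $d\ge2$: small data in the critical Sobolev spaces. *Ann. of Math.* 173 (2011).

[3] A. A. Belavin and A. M. Polyakov. Metastable states of two-dimensional isotropic ferromagnets. *JETP Lett.* 22 (1975).

[4] H. Brezis and J.-M. Coron. Large solutions for harmonic maps in two dimensions. *Comm. Math. Phys.* 92 (1983).

[5] N. R. Cooper. Propagating magnetic vortex rings in ferromagnets. *Phys. Rev. Lett.* 82 (1999).

[6] M. del Pino, R. Juneman, M. Musso and J. Wei. On the vortex filament conjecture for the Gross–Pitaevskii equation. arXiv:2609.13078.

[7] T. Eiter, R. Lasarzik and M. Śliwiński. Existence and selection of solutions in the energy-variational framework with applications in fluid dynamics. arXiv:2601.20455.

[8] E. Emmrich and R. Lasarzik. Weak-strong uniqueness for the general Ericksen–Leslie system in three dimensions. arXiv:1712.00660.

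[9] J. Fischer, T. Laux and T. M. Simon. Convergence rates of the Allen–Cahn equation to mean curvature flow: a short proof based on relative entropies. *SIAM J. Math. Anal.* 52 (2020).

[10] R. L. Jerrard. Vortex filament dynamics for Gross–Pitaevsky type equations. *Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)* 1 (2002).

[11] R. L. Jerrard and D. Smets. On the motion of a curve by its binormal curvature. *J. Eur. Math. Soc.* 17 (2015).

[12] R. L. Jerrard and D. Smets. Leapfrogging vortex rings for the three dimensional Gross–Pitaevskii equation. arXiv:1606.05103.

[13] R. L. Jerrard and D. Smets. Dynamics of nearly parallel vortex filaments for the Gross–Pitaevskii equation. arXiv:2006.03827.

[14] M. Kobayashi and M. Nitta. Nonrelativistic Nambu–Goldstone modes propagating along a Skyrmion line. *Phys. Rev. D* 90 (2014).

[15] M. Kurzke, C. Melcher, R. Moser and D. Spirn. Ginzburg–Landau vortices driven by the Landau–Lifshitz–Gilbert equation. *Arch. Ration. Mech. Anal.* 199 (2011).

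[16] F.-H. Lin and J. Shatah. Soliton dynamics in planar ferromagnets and anti-ferromagnets. *J. Zhejiang Univ. Sci.* 4 (2003).

[17] F.-H. Lin and C. Wang. Harmonic and quasi-harmonic spheres, Part III. *Ann. Inst. H. Poincaré Anal. Non Linéaire* 19 (2002).

[18] F.-H. Lin and J. Wei. Traveling wave solutions of the Schrödinger map equation. *Comm. Pure Appl. Math.* 63 (2010).

[19] F. Merle, P. Raphaël and I. Rodnianski. Blowup dynamics for smooth data equivariant solutions to the critical Schrödinger map problem. *Invent. Math.* 193 (2013).

[20] A. J. Niemi and P. Sutcliffe. Leapfrogging vortex rings in the Landau–Lifshitz equation. *Nonlinearity* 27 (2014).

[21] N. Papanicolaou and T. N. Tomaras. Dynamics of magnetic vortices. *Nuclear Phys. B* 360 (1991).

[22] S. Serfaty. Mean field limits of the Gross–Pitaevskii and parabolic Ginzburg–Landau equations. *J. Amer. Math. Soc.* 30 (2017).

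[23] J. Simon. Compact sets in the space $L^p(0,T;B)$. *Ann. Mat. Pura Appl.* 146 (1987).

[24] P.-L. Sulem, C. Sulem and C. Bardos. On the continuous limit for a system of classical spins. *Comm. Math. Phys.* 107 (1986).
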